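# Optimal exponents for lifts of the cut polytope, with and without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fawzi, Saunderson and Parrilo proved that equivariant semidefinite lifts of the cut polytope have size at least $2^{(0.811\ldots-o(1))n}$. We improve this to $2^{n-o(n)}$, which has the optimal exponent. We also prove, with no symmetry assumption, that every semidefinite lift has at least $2^{n-O(\sqrt{n\log n})}$ scalar variables. Hence the linear extension complexity of the cut polytope is $2^{n-o(n)}$, improving the lower bound $1.5^n$, and every semidefinite lift has matrix size at least $2^{n/2-o(n)}$.

## 1. Introduction

Let
$$P_n=\mathrm{CUT}_{n+1}=\operatorname{conv}\{\sigma\sigma^T:\sigma\in\{\pm1\}^{n+1}\}.$$
This polytope has $2^n$ vertices and is affinely isomorphic to the correlation polytope on $n$ variables. A *psd lift* is a representation $P_n=\pi(Q)$, where $\pi$ is linear and $Q$ is the intersection of the cone $\mathbf S^d_+$ with an affine subspace. Its *size* is $d$ and its *dimension* is $\dim Q$.

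The group of signed permutation matrices acts on $P_n$ by congruence. Following [FSP], the lift is *equivariant* if this group has a representation $\rho$ on $\mathbb R^d$ such that, for every group element $g$, the map $Y\mapsto\rho(g)Y\rho(g)^T$ preserves the affine subspace and
$$\pi(\rho(g)Y\rho(g)^T)=g\,\pi(Y)\,g^T\qquad(Y\in Q).$$
Writing points as convex combinations of vertices gives a *trivial lift*. It is an equivariant linear program with $2^n$ variables.

### Previous results

**Equivariant lifts.** The structure theorem of [FSP] converts an equivariant lift of an orbitope into sum-of-squares certificates from a small invariant subspace. With Laurent's degree bound [La], it gives their main theorem on the cut polytope [FSP, Theorem 3]: equivariant lifts of $\mathrm{CUT}_n$ have size at least $\binom n{\lceil n/4\rceil}$. Related results for permutation representations appear in [LRST] and [B+].

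**Linear lifts.** Fiorini et al. [F+] proved the lower bound $2^{\Omega(n)}$, and Kaibel and Weltge [KW] proved $1.5^n$. Fawzi and Parrilo [FP] proved exponential bounds for products of psd cones of fixed size.

**General psd lifts.** Lee, Raghavendra and Steurer [LRS] proved the lower bound $2^{\Omega(n^{2/13})}$. Kothari and Lin [KL] recently proved $\exp(\Omega(n/\log^2n))$ for approximating Max 3-XOR and other constraint satisfaction problems.

A recent preprint of OpenAI [O] shows that the matrix $|M\cap\delta(U)|-1$, indexed by odd sets $U$ and perfect matchings $M$, has psd rank at least $2^{cn}$ for an unspecified $c>0$. This transfers to the cut polytope: add the penalty $(|U|-1-2\sum_j2^jy_j)^2$ in $O(\log n)$ further binary variables $y_j$.

### New results

Logarithms are to base 2.

**Theorem 1.** *Every equivariant psd lift of $P_n$ has size at least $2^{n-o(n)}$.*

**Theorem 2.** *There is an absolute constant $C$ such that, for $n\ge2$, every psd lift of $P_n$ of size $d$, equivariant or not, has dimension at least*
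$$2^{\,n-C\sqrt{\log d\,\log n}}.$$

**Corollary 3.** *If $P_n$ is a linear image of an affine slice of $\mathbf S_+^{d_1}\times\dots\times\mathbf S_+^{d_k}$, then*
$$v:=\sum_i\binom{d_i+1}2\ \ge\ 2^{\,n-C\sqrt{n\log n}}.$$
*In particular, every linear lift has at least $2^{n-O(\sqrt{n\log n})}$ inequalities, and every psd lift has size at least $2^{n/2-O(\sqrt{n\log n})}$.*

*Proof.* We may assume $v\le2^n$. The block-diagonal lift has size at most $v$ and dimension at most $v$. Apply Theorem 2. ∎

| Quantity | Previous lower bound | This paper |
|---|---|---|
| Size of an equivariant psd lift | $2^{(0.811\ldots-o(1))n}$ [FSP] | $2^{n-o(n)}$ |
| Size of a linear lift | $1.5^n$ [KW] | $2^{n-o(n)}$ |
| Scalar variables in a psd lift | $2^{cn}$, via [O] | $2^{n-o(n)}$ |
| Size of a psd lift | $2^{cn}$, via [O] | $2^{n/2-o(n)}$ |

The trivial lift shows that the exponents in the first three rows are optimal. We do not determine the exponent in the last row. Our improvement of [FSP] concerns its cut polytope theorem; we leave the dimension bound in its general structure theorem unchanged. Unlike [KL] and [O], we treat only exact lifts.

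## 2. Preliminaries

Index the vertices of $P_n$ by $x\in\{0,1\}^n$, through $\sigma(x)=(1,(-1)^{x_1},\dots,(-1)^{x_n})$. Affine functions on $P_n$ then correspond to polynomials of degree at most two in $x$.

Expectations over $x$ are uniform, and $\|g\|^2=\mathbb E_x|g(x)|^2$. For matrices, $\|\cdot\|_*$ is the trace norm.

We use the standard factorization theorem ([GPT]; see also [FSP, Appendix B]) in the following form.

**Lemma 4.** *Let $P_n=\pi(Q)$ be a psd lift of size $d$, and choose any $B_x\in Q$ with $\pi(B_x)=\sigma(x)\sigma(x)^T$. For every polynomial $f$ of degree at most two that is nonnegative on $\{0,1\}^n$, there is $U\in\mathbf S_+^d$ with $f(x)=\operatorname{tr}(UB_x)$ for all $x$.*

*Proof.* Restrict to the smallest face of $\mathbf S^d_+$ containing $Q$. Slater's condition then holds, and semidefinite duality gives the claim when $\min f=0$. For the general case, add a nonnegative multiple of $1=x_1+(1-x_1)$. ∎

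## 3. Lifts without symmetry: proof of Theorem 2

We use only the hypermetric, or Boros–Hammer, inequalities $\ell(\ell-1)\ge0$, where $\ell$ is an affine form with integer coefficients [BH]. If the lift has small dimension, a random integer projection turns all its coordinate functions into smooth functions of a few real variables. We differentiate a Gram matrix of certificates in these variables. The derivative has low rank, yet it is close to a nonzero multiple of the identity.

### 3.1 Parameters

Fix a lift of size $d$ and dimension $s$, and fix $B_x$ as in Lemma 4. Let $\mathcal F$ be the real span of the constant function and the entries of $x\mapsto B_x$. Then $\dim\mathcal F\le s+1$.

Since $\binom{n+1}2=\dim P_n\le\binom{d+1}2$, we have $d\ge n$. Put $\tau=\sqrt{\log d\,\log n}\ge\log n$. By enlarging $C$, we may assume that $n$ is large and $\tau\le n$.

Let $m=\lceil\tau/\log n\rceil$, so that $m+1\le n$. Let $L$ be the least power of two with $N:=(L/2)^m\ge2d^2$. Define
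$$\beta=\tfrac14(\pi n^3)^{-(m+1)},\qquad M=\lceil n^9L^2/\beta\rceil,\qquad r=\frac{\pi n}M,\qquad F=2n^4L^2M^2,$$
$$\eta=2^mLM\sqrt{(s+1)2^{-n}}.$$
We have $m\log n\le2\tau$ and $(\log d)/m\le\tau$. So each of $n,2^m,L,\beta^{-1},M,F$ is at most $2^{O(\tau)}$. It therefore suffices to prove
$$\eta\ \ge\ \frac{\beta}{28\,nF}.\tag{1}$$

Index the coordinates of $\mathbb R^{m+1}$ by $0,\dots,m$, and let
$$\mathcal C=\{(L,c_1,\dots,c_m):\ c_j\text{ odd},\ 0<c_j<L\},\qquad|\mathcal C|=N.$$

### 3.2 A smooth extension that respects hyperplanes

**Lemma 5.** *There exist*

- *an affine map $z:\{0,1\}^n\to\mathbb Z^{m+1}$ with $\|z(x)\|_\infty\le nM$,*
- *numbers $\eta_c\ge0$, for $c\in\mathcal C$, with $\sum_c\eta_c^2\le N\eta^2$, and*
- *a linear map $g\mapsto\tilde g$ from $\mathcal F$ to smooth real functions on $\mathbb R^{m+1}$,*

*with the following properties.*

*(a) $\tilde1(0)\ge\beta$.*

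*(b) $|\partial_u^k\tilde g(y)|\le(r\|u\|_1)^k\|g\|$ for all $u,y\in\mathbb R^{m+1}$ and $k\ge0$.*

*(c) Let $c\in\mathcal C$ and $t\in\mathbb Z$. Suppose $g(x)=0$ whenever $c\cdot z(x)=t$. Then $|\tilde g(y)|\le\eta_c\|g\|$ for every real $y$ with $c\cdot y=t$.*

*Proof.* **Step 1: a second moment bound.** This is a variant of Lindsey's lemma. Let $A$ be an $(m+1)\times n$ matrix with independent entries uniform in $\{1,\dots,M\}$. For $\xi\in\mathbb R^{m+1}$ define $w(\xi)\ge0$ by
$$w(\xi)^2=\sum_h\big|\mathbb E_x\,h(x)e^{i\xi\cdot Ax}\big|^2,$$
where $h$ runs over an orthonormal basis of $\mathcal F$.

Call $\xi$ *high* if one of its coordinates is at distance more than $r$ from $2\pi\mathbb Z$. Let $\phi=\mathbb E\,e^{i\xi\cdot a}$, where $a$ is a column of $A$. For high $\xi$, summing a geometric series gives $|\phi|\le\pi/(Mr)=1/n$.

The matrix $(\mathbb E_A\,e^{i\xi\cdot A(x-x')})_{x,x'}$ is the $n$th tensor power of $\begin{pmatrix}1&\bar\phi\\ \phi&1\end{pmatrix}$. Its operator norm is $(1+|\phi|)^n\le e$. Since $\sum_xh(x)^2=2^n$, we obtain
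$$\mathbb E_A\,w(\xi)^2\le e\,(s+1)2^{-n}\qquad(\xi\text{ high}).\tag{2}$$

**Step 2: tubes.** Let $\Omega=[-r,r]^{m+1}$ and
$$T_c=\{\theta c+\zeta:\ |\theta|\le\pi,\ \zeta_0=0,\ \|\zeta\|_\infty\le2r\}.$$
Taking $\theta=\xi_0/L$ shows that $\Omega\subseteq T_c$. Also
$$\frac{\operatorname{vol}T_c}{\operatorname{vol}\Omega}=\frac{2\pi L(4r)^m}{(2r)^{m+1}}=\frac{2^mLM}n.$$

Every point of $T_c\setminus\Omega$ is high. To see this, suppose $\xi=\theta c+\zeta\in T_c$ is not high. Then $|\theta L-2\pi k|\le r$ for an integer $k$ with $|k|<L$. Coordinate 1 shows that $2\pi kc_1/L$ is within $4r$ of $2\pi\mathbb Z$. As $4r<2\pi/L$, it follows that $L$ divides $kc_1$. Since $c_1$ is odd, $k=0$. Thus $\|\xi\|_\infty\le3r$, and a point of this size that is not high lies in $\Omega$.

Set
$$\eta_c=\frac1{\operatorname{vol}\Omega}\int_{T_c\setminus\Omega}w(\xi)\,d\xi.$$
By Cauchy–Schwarz and (2), $\mathbb E_A\eta_c^2\le\eta^2$. Fix $A$ with $\sum_c\eta_c^2\le N\eta^2$.

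**Step 3: the extension.** For a point $x^*\in\{0,1\}^n$ to be chosen, put
$$z(x)=A(x-x^*),\qquad\hat g(\xi)=\mathbb E_x\,g(x)e^{i\xi\cdot z(x)},\qquad\tilde g(y)=\frac1{\operatorname{vol}\Omega}\int_\Omega e^{-i\xi\cdot y}\hat g(\xi)\,d\xi.$$
The function $\tilde g$ is real because $\Omega=-\Omega$. Property (b) follows from $|\hat g|\le\|g\|$.

The mean of $\tilde1(0)$ over $x^*$ is the mean of $|\mathbb E_xe^{i\xi\cdot Ax}|^2$ over $\xi\in\Omega$. If $\|\xi\|_\infty\le1/(n^2M)$, then $|\xi\cdot Ax|\le1$ for all $x$, so the integrand is at least $\cos^21>1/4$. These $\xi$ form a fraction $(\pi n^3)^{-(m+1)}$ of $\Omega$. Hence some $x^*$ satisfies (a).

Now take $g,c,t,y$ as in (c). For each fixed $\zeta$,
$$\int_{-\pi}^\pi e^{-i(\theta c+\zeta)\cdot y}\,\hat g(\theta c+\zeta)\,d\theta=\mathbb E_x\Big[g(x)e^{i\zeta\cdot(z(x)-y)}\int_{-\pi}^\pi e^{i\theta(c\cdot z(x)-t)}d\theta\Big]=0,$$
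because $c\cdot z(x)-t$ is a nonzero integer whenever $g(x)\ne0$. So $e^{-i\xi\cdot y}\hat g(\xi)$ integrates to zero over $T_c$. Its integral over $\Omega$ is therefore minus its integral over $T_c\setminus\Omega$. Since $|\hat g(\xi)|\le w(\xi)\|g\|$ for $g\in\mathcal F$, property (c) follows. ∎

By (b) and Taylor's theorem,
$$\Big|\partial_u\tilde g(0)-\frac{\tilde g(u)-\tilde g(-u)}2\Big|\le2r^3\|g\|\qquad(\|u\|_1\le2).\tag{3}$$

### 3.3 The derivative of the Gram matrix

For $c\in\mathcal C$ let
$$\ell_c(x)=c\cdot z(x),\qquad f_c=\ell_c(\ell_c-1).$$
The form $\ell_c$ is integer valued and $|\ell_c|\le n^2LM$, so $0\le f_c\le F$. Lemma 4 gives $f_c(x)=\operatorname{tr}(U_cB_x)$ with $U_c\succeq0$. Define the $N\times N$ matrix
$$G(x)_{cc'}=\operatorname{tr}\big(U_c^{1/2}B_xU_{c'}^{1/2}\big).$$
It is the Gram matrix of the matrices $B_x^{1/2}U_c^{1/2}$. In particular it is symmetric and psd, with diagonal entries $f_c(x)$. Its row $c$ vanishes whenever $\ell_c(x)=0$.

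The entries of $G$ lie in $\mathcal F$. Applying Lemma 5 entrywise, define the symmetric matrices
$$H_j=\partial_j\tilde G(0)\qquad(0\le j\le m).$$
We can write $G(x)=V^T(I\otimes B_x)V$ for a fixed $d^2\times N$ matrix $V$. By linearity,
$$\operatorname{rank}H_0\le d^2\le N/2.\tag{4}$$

For $1\le j\le m$ let $D_j=\operatorname{diag}(c_j)_{c\in\mathcal C}$. Put $\delta=F(\eta+2r^3)$.

**Claim 1.** *For $1\le j\le m$, $\ \|D_jH_0-H_0D_j\|_*\le2LN\delta$.*

Let $X=H_j-L^{-1}D_jH_0$, and choose an orthogonal matrix $O$ with $\|X\|_*=\operatorname{tr}(XO)$. The function $g_c(x)=(G(x)O)_{cc}$ lies in $\mathcal F$ and vanishes where $\ell_c=0$. By Cauchy–Schwarz for the psd form $G(x)$,
$$\sum_cg_c(x)^2\le\sum_cG(x)_{cc}\,(O^TG(x)O)_{cc}\le F\operatorname{tr}G(x)\le NF^2.$$

Let $u=e_j-(c_j/L)e_0$. Then $c\cdot u=0$, $\|u\|_1\le2$, and $(XO)_{cc}=\partial_u\tilde g_c(0)$. By (3) and Lemma 5(c) at the points $\pm u$,
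$$\|X\|_*\le\sum_c(\eta_c+2r^3)\|g_c\|\le N\delta.$$
Finally, $D_jH_0-H_0D_j=L(X^T-X)$, because $H_0$ and $H_j$ are symmetric. This proves the claim.

**Claim 2.** *The diagonal part of $H_0$ satisfies $\|H_0-\operatorname{Diag}H_0\|_*\le2\pi mLN\delta$.*

For $\theta\in[-\pi,\pi]^m$ let $D_\theta=\sum_j\theta_jD_j$. Differentiating $t\mapsto e^{itD_\theta}H_0e^{-itD_\theta}$ and using Claim 1 gives
$$\|e^{iD_\theta}H_0e^{-iD_\theta}-H_0\|_*\le\|D_\theta H_0-H_0D_\theta\|_*\le2\pi mLN\delta.$$
Distinct elements of $\mathcal C$ differ by a nonzero integer in some coordinate $j\ge1$. So the mean of $e^{iD_\theta}H_0e^{-iD_\theta}$ over $\theta$ is $\operatorname{Diag}H_0$, and the claim follows.

**Claim 3.** *With $\lambda=L\,\tilde1(0)$, we have $\|\operatorname{Diag}H_0+\lambda I\|_*\le N(\delta+L^2r)$.*

The function $f_c-(L^2\mp L)\in\mathcal F$ has norm at most $F$ and vanishes where $\ell_c=\pm L$. Since $c\cdot(\pm e_0)=\pm L$, Lemma 5(c) gives
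$$\big|\tilde f_c(\pm e_0)-(L^2\mp L)\,\tilde1(\pm e_0)\big|\le\eta_cF.$$
By Lemma 5(b), $|\tilde1(\pm e_0)-\tilde1(0)|\le r$. As $(H_0)_{cc}=\partial_0\tilde f_c(0)$, inequality (3) yields
$$|(H_0)_{cc}+\lambda|\le F(\eta_c+2r^3)+L^2r.$$
Summing over $c$ proves the claim.

**Conclusion.** By (4), $H_0+\lambda I$ has the eigenvalue $\lambda\ge L\beta$ with multiplicity at least $N/2$. Claims 2 and 3 therefore give
$$\frac{NL\beta}2\le\|H_0+\lambda I\|_*\le N\big(2\pi mL\delta+\delta+L^2r\big).$$
Dividing by $NL$, we get
$$\beta/2\le7nF\eta+14nFr^3+Lr.$$
By the choice of $M$, we have $Fr^3=2\pi^3n^7L^2/M\le2\pi^3\beta/n^2$ and $Lr\le\pi\beta/n^8$. For large $n$ the last two terms thus sum to at most $\beta/4$. This proves (1), and with it Theorem 2. ∎

## 4. Equivariant lifts: proof of Theorem 1

Write $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$. A small invariant space can contain characters of both very low and very high degree. The proof in [FSP] removes the high degrees by identifying variables in pairs, which costs half of the variables. We show directly that low and high degrees together do not suffice.

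**Proposition 6.** *Fix $0<\varepsilon<1$. For all large $n$ there is a quadratic polynomial $f\ge0$ on $\{0,1\}^n$ that is not a sum of squares of functions in*
$$V_\varepsilon=\operatorname{span}\{\chi_S:\ |n-2|S||\ge\varepsilon n\}.$$

*Proof of Theorem 1 from Proposition 6.* This reduction is the product case of the structure theorem in [FSP]. Take an equivariant lift of size $d$ and a point $Y\in Q$ above the all-ones matrix. Put $\rho_x=\rho(\operatorname{diag}\sigma(x))$. Lemma 4, applied with $B_x=\rho_xY\rho_x^T$ to the polynomial of Proposition 6, gives
$$f(x)=\|U^{1/2}\rho_xY^{1/2}\|_F^2.$$
The entries of $\rho_x$ are linear combinations of the characters occurring in the representation $x\mapsto\rho_x$ of $\mathbb Z_2^n$. There are at most $d$ such characters. They are closed under permutations of the $n$ coordinates, because permutation matrices normalize the diagonal sign matrices.

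By Proposition 6, some $\chi_S$ with $|n-2|S||<\varepsilon n$ occurs. Hence
$$d\ge\binom n{|S|}\ge\frac{2^{nH((1-\varepsilon)/2)}}{n+1},$$
where $H$ is the binary entropy. As $\varepsilon$ is arbitrary, the theorem follows. ∎

It remains to prove Proposition 6. The inequality $f\ge0$ will say that all points of a lattice are far from a deep hole. The choice of lattice is suggested by the $\sqrt m$ loss in the Fourier certificates of Aharonov and Regev [AR] for the closest vector problem in dimension $m$.

Notation from Section 3 is no longer in force. Unless stated otherwise, constants may depend on $\varepsilon$ but not on $n$.

### 4.1 Concentration on the torus

For a vector-valued function $g$ on $\{0,1\}^n$, put
$$g^\sharp(\psi)=2^{-n/2}\sum_xg(x)e^{i\psi\cdot x},\qquad\psi\in\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n.$$
With Haar probability measure on $\mathbb T^n$, Parseval's identity gives
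$$\mathbb E_x\big[|g(x)|^2e^{i\theta\cdot x}\big]=\int\langle g^\sharp(\psi+\theta),g^\sharp(\psi)\rangle\,d\psi.\tag{5}$$
Let $W=\{\psi:|\sum_i\cos\psi_i|\ge\varepsilon n/4\}$.

**Lemma 7.** *If all coordinates of $g$ lie in $V_\varepsilon$, then $\int_{W^c}|g^\sharp|^2\le2e^{-\varepsilon^2n/64}\|g\|^2$.*

*Proof.* Write $g=g_++g_-$, where $g_\pm$ uses the characters with $\pm(n-2|S|)\ge\varepsilon n$. Let $X_i$ be the operator that flips bit $i$, and let $t=\varepsilon/8$. Integrating coordinate by coordinate gives
$$\int\prod_i(1\mp t\cos\psi_i)\,|g_\pm^\sharp|^2\,d\psi=\Big\langle g_\pm,\prod_i(1\mp tX_i/2)\,g_\pm\Big\rangle\le e^{-t\varepsilon n/2}\|g_\pm\|^2.$$
The inequality holds because the eigenvalue on $\chi_S$ is $(1\mp t/2)^{n-|S|}(1\pm t/2)^{|S|}$.

The product in the integral is positive. Since $\ln(1+u)\ge u-u^2$ for $|u|\le1/2$, it is at least $e^{-t\varepsilon n/4-t^2n}$ outside $W$. Hence $\int_{W^c}|g_\pm^\sharp|^2\le e^{-\varepsilon^2n/64}\|g_\pm\|^2$. The lemma follows because $g_+$ and $g_-$ are orthogonal. ∎

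### 4.2 A kernel and a lattice

Let $K=\lceil32/\varepsilon^2\rceil$. Convolve a smooth radial bump on $\mathbb R^{K+1}$, supported in the ball of radius $1/2$, with itself, and normalize. This gives a smooth even function $k$, supported in $[-1,1]$, with $k(0)=1$ and
$$k(|\zeta|)=\mathbb E\,e^{i\zeta\cdot Z}\qquad(\zeta\in\mathbb R^{K+1}).$$
Here $Z$ is a rotation-invariant random vector with all moments finite. Put $\nu=\mathbb EZ_1^2$.

In any dimension $m$, the function $\kappa(\xi)=k(|\xi|)$ is smooth on $\mathbb R^m$ and satisfies $-\Delta\kappa(0)=m\nu$. Note that $\nu$ does not depend on $m$.

Let $\omega_m$ be the volume of the unit ball, so that $\omega_m^{2/m}\le2\pi e/m$. The Minkowski–Hlawka theorem [Ca] gives a lattice in $\mathbb R^m$ of packing density at least $2^{-m}$. After scaling, we get a lattice $\Gamma$ with minimum distance $2K+2$ and $\det\Gamma\le\omega_m(2K+2)^m$. Let
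$$\Lambda=\{a:\ a\cdot\gamma\in2\pi\mathbb Z\text{ for all }\gamma\in\Gamma\}.$$
The covering radius $R$ of $\Lambda$ satisfies $\omega_mR^m\ge\det\Lambda=(2\pi)^m/\det\Gamma$. Hence $R\ge m/(e(2K+2))$. We can therefore fix $m\ge K$, depending only on $\varepsilon$, so that
$$R^2-m\nu\ge1.\tag{6}$$
Fix also a point $p$ at distance $R$ from $\Lambda$. Let $T=\mathbb R^m/\Gamma$, with Lebesgue measure. For $q\in\mathbb R^m$ define a function on $T$ by
$$D_q(\xi)=\sum_{\gamma\in\Gamma}\kappa(\xi+\gamma)\,e^{-i(\xi+\gamma)\cdot q}.$$

The next lemma says that $D_q$ is almost positive definite on any union of $K$ small balls. Its proof removes the phases one component at a time, as in Grigoriev's lower bound for parity [Gr].

**Lemma 8.** *Let $0<r<1/2$, and let $u$ be a square-integrable vector-valued function on $T$, supported on a union of at most $K$ balls of radius $r$. Then, uniformly in $q$ and in the balls,*
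$$\iint D_q(\xi-\xi')\langle u(\xi),u(\xi')\rangle\,d\xi\,d\xi'\ge-O(r^{m+4})\int|u|^2.$$

*Proof.* Join two centers if their distance in $T$ is at most 2. Balls in different components of this graph are more than 1 apart and do not interact. So we may assume the graph is connected.

Lift the centers to $\mathbb R^m$ along a spanning tree. The union of the lifted balls has diameter less than $2K$, so it maps bijectively onto the original union. If $\delta$ is a difference of two of its points, only $\gamma=0$ contributes to $D_q(\delta)$. Thus $D_q(\delta)=\kappa(\delta)e^{-i\delta\cdot q}$. Replacing $u(\xi)$ by $e^{-i\xi\cdot q}u(\xi)$ on the lifted balls, we may take the kernel to be $\kappa$.

The lifted centers lie in a translate of a $K$-dimensional subspace $E$. Write $\delta=\delta'+\delta''$ with $\delta'\in E\cong\mathbb R^K$ and $\delta''\perp E$. Then $|\delta''|\le2r$.

Write $Z=(Z',Z'')\in\mathbb R^K\times\mathbb R$. Since $\cos t=e^{-t^2/2}+O(t^4)$ for all real $t$,
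$$\kappa(\delta)=\mathbb E\big[e^{i\delta'\cdot Z'}\cos(|\delta''|Z'')\big]=\mathbb E\big[e^{i\delta'\cdot Z'}e^{-(Z'')^2|\delta''|^2/2}\big]+O(r^4).$$
The last expectation is a positive definite function of $\delta\in\mathbb R^m$, being an average of products of characters and Gaussians. So the double integral is at least $-O(r^4)(\int|u|)^2$. The support of $u$ has volume $O(r^m)$, and Cauchy–Schwarz finishes the proof. ∎

### 4.3 The quadratic polynomial

Let $M=n^{m+2}$, and fix a basis of $\Lambda$. Choose $a_1,\dots,a_n\in\Lambda$ with independent basis coefficients uniform in $\{1,\dots,M\}$.

Let $r=C_0/M$ for a large constant $C_0$. If $\operatorname{dist}(\xi,\Gamma)\ge r$, the inner product of $\xi$ with some basis vector is at distance $\Omega(r)$ from $2\pi\mathbb Z$. For $C_0$ large enough, a geometric sum then gives $|\mathbb E\,e^{i\xi\cdot a_j}|\le\varepsilon^2/64$.

The functions $\xi\mapsto e^{i\xi\cdot a_j}$ are $O(M)$-Lipschitz. Apply Hoeffding's inequality on a sufficiently fine net of $T$ with $O(M^m)=n^{O(1)}$ points. For large $n$, we can then fix the $a_j$ so that
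$$\Big|\frac1n\sum_je^{i\xi\cdot a_j}\Big|\le\frac{\varepsilon^2}{32}\qquad\text{whenever }\operatorname{dist}(\xi,\Gamma)\ge r.\tag{7}$$

Write $Ax=\sum_jx_ja_j$. The map $A^T\xi=(\xi\cdot a_j)_j$ is a homomorphism $T\to\mathbb T^n$. We need two consequences of (7).

First, if $\operatorname{dist}(\xi,\Gamma)\ge r$, the AM–GM inequality gives
$$|\mathbb E_xe^{i\xi\cdot Ax}|^2=\prod_j\frac{1+\cos(\xi\cdot a_j)}2\le(33/64)^n.\tag{8}$$

Second, for every $\psi\in\mathbb T^n$,
$$\{\xi\in T:\ \psi+A^T\xi\in W\}\ \text{ is covered by at most $K$ balls of radius }r.\tag{9}$$
This is the argument of the Johnson bound. Suppose the set contains points $\xi_1,\dots,\xi_J$ at pairwise distances at least $r$. Consider the $J$ unit vectors $n^{-1/2}(e^{i(\psi_j+\xi_l\cdot a_j)})_j$. Each has inner product of modulus at least $\varepsilon/4$ with $n^{-1/2}(1,\dots,1)$. By (7), their Gram matrix has norm at most $1+J\varepsilon^2/32$. Hence $J\varepsilon^2/16\le1+J\varepsilon^2/32$, and so $J\le K$. A maximal separated family now gives (9).

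The vector $Ax$ takes at most $(nM+1)^m$ values. Choose $b\in\Lambda$ with $\Pr_x[Ax=b]\ge(nM+1)^{-m}$, and define
$$y(x)=Ax-b-p,\qquad f(x)=|y(x)|^2-R^2.$$
By the choice of $p$, we have $0\le f\le O(n^2M^2)$. We estimate the real number
$$\mathcal L=\int_{\mathbb R^m}\kappa(\xi)\,\mathbb E_x\big[f(x)e^{i\xi\cdot y(x)}\big]\,d\xi$$
in two ways.

**Upper bound.** Integration by parts gives
$$\mathcal L=\int(-\Delta\kappa-R^2\kappa)(\xi)\,e^{-i\xi\cdot p}\;\mathbb E_xe^{i\xi\cdot(Ax-b)}\,d\xi.$$
By (8), the region $r\le|\xi|\le1$ contributes at most $e^{-\Omega(n)}$ in absolute value. For $|\xi|<r$, the factor in front of the expectation is $-(R^2-m\nu)+O(r)$. Fourier inversion on $T$, together with (8), gives
$$\int_{|\xi|<r}\mathbb E_xe^{i\xi\cdot(Ax-b)}\,d\xi=\det\Gamma\cdot\Pr[Ax=b]+O(e^{-\Omega(n)}).$$
By (6), there is thus a constant $c>0$ with
$$\mathcal L\le-c\,(nM)^{-m}+O(M^{-m-1})+e^{-\Omega(n)}.\tag{10}$$

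**Lower bound.** Suppose $f=|g|^2$, where all coordinates of $g$ lie in $V_\varepsilon$. Let $h=g^\sharp1_W$ and $h_\psi(\xi)=h(\psi+A^T\xi)$. We have $\|g\|^2=\mathbb Ef=n^{O(1)}$. So by (5) and Lemma 7, up to an error $e^{-\Omega(n)}$, the number $\mathcal L$ equals
$$\int_TD_{b+p}(\xi)\int\langle h(\psi+A^T\xi),h(\psi)\rangle\,d\psi\,d\xi.$$
By translation invariance in $\psi$, this expression is
$$\frac1{\det\Gamma}\int\!\!\iint D_{b+p}(\xi-\xi')\langle h_\psi(\xi),h_\psi(\xi')\rangle\,d\xi\,d\xi'\,d\psi.$$
By (9), Lemma 8 applies to each $h_\psi$. Moreover,
$$\frac1{\det\Gamma}\iint|h_\psi(\xi)|^2\,d\xi\,d\psi=\int|h|^2\le\mathbb Ef=O(n^2M^2).$$
Therefore
$$\mathcal L\ge-O(n^2M^{-m-2})-e^{-\Omega(n)}.\tag{11}$$

Recall that $M=n^{m+2}$ and that $m$ is fixed. Inequality (10) gives $(nM)^m\mathcal L\le-c+o(1)$, while (11) gives $(nM)^m\mathcal L\ge-o(1)$. For large $n$ this is a contradiction. This proves Proposition 6 and completes the proof of Theorem 1. ∎
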